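# The Tracy–Widom window of the Sherrington–Kirkpatrick model and the crossover law at $\beta-1\asymp N^{-1/6}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the free energy of the Ising Sherrington–Kirkpatrick model for $N^{-1/3}\sqrt{\log N}\ll\beta-1\lesssim N^{-1/6}$. It is Tracy–Widom throughout $\beta-1\ll N^{-1/6}$, and this exponent is sharp. At $\beta=1+tN^{-1/6}$ the fluctuations have order $N^{1/6}$ and follow a new one-parameter family of laws. These are renormalized maxima of an Airy quadratic form plus an independent quartic Gaussian field.

## 1. Introduction

Let $W$ be an $N\times N$ GOE matrix with $\operatorname{Var}W_{ij}=(1+\delta_{ij})/N$ and eigenvalues $\lambda_1>\dots>\lambda_N$. The Sherrington–Kirkpatrick (SK) partition function is
$$Z_N(\beta)=2^{-N}\sum_{\sigma\in\{\pm1\}^N}e^{\beta\sigma^TW\sigma/2}.$$
Its spherical analogue $Z_N^{\rm sph}(\beta)$ uses the uniform probability measure $\mu_0$ on the sphere of radius $\sqrt N$. Put
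$$f(b)=\begin{cases}b^2/4,&b\le1,\\ b-\frac34-\frac12\log b,&b\ge1,\end{cases}\qquad \beta=1+\tau,\quad q_0=1-\frac1\beta,\quad B_0=\frac{N^{1/3}\tau}2 .$$

### Previous results

For the spherical model, Baik and Lee [BL] proved Tracy–Widom fluctuations at fixed $\beta>1$. Landon [L] treated $\beta=1$ and proved, for bounded $\tau\gg N^{-1/3}\sqrt{\log N}$, that
$$B_0^{-1}\big(\log Z_N^{\rm sph}(\beta)-Nf(\beta)+\tfrac1{12}\log N\big)\Rightarrow \mathrm{TW}_1. \tag{1.1}$$
(For the factor $2$ in $B_0$, see [CLSX, Remark 2.1].) The window $\tau\asymp N^{-1/3}\sqrt{\log N}$ was completed in [JKOP].

For the Ising model, fixed $\beta<1$ is classical [ALR]. Following [CL, DK, S], Du and Huang [DH] settled $\beta=1$. The best near-critical result on the low-temperature side is due to Cheng, Liu, Shao and Xu [CLSX, Theorem 2.1]. They treat the window and prove (1.1) for $Z_N$ when
$$N^{-1/3}\sqrt{\log N}\ll\tau\ll N^{-1/4}.\tag{1.2}$$
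Both [DH] and [CLSX] obtain their limit laws from $Z_N/Z_N^{\rm sph}\to1$, so they concern the regime in which the two models agree.

At fixed $\beta>1$, the preprints [O] prove that the variance is asymptotic to $c(\beta)N^{1/3}$ and that a limit law exists. The Tracy–Widom scale $N^{1/3}\tau$ must therefore break down at some point. Physicists predicted that replica symmetry breaking becomes visible when $N\tau^6$ is large [ABMM]. We identify the law at that threshold.

### New results

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the joint limit of $N^{2/3}(\lambda_j-2)$ [RRV]. Independently, let
$$H(y)=\sum g_{i_1i_2i_3i_4}\,y_{i_1}y_{i_2}y_{i_3}y_{i_4}$$
have i.i.d. standard Gaussian coefficients. Define
$$\Xi_k(\theta)=\max_{y\in\mathbb R^k,\ |y|=1}\Big\{\sum_{j\le k}\mathfrak a_jy_j^2+\theta H(y)\Big\}-\kappa\,\theta^2k^{1/3},\qquad \kappa=(12/\pi^2)^{1/3}.$$

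**Theorem 1.** *For each $\theta\ge0$, $\Xi_k(\theta)$ converges in law as $k\to\infty$ to a real random variable $\Xi(\theta)$, and $\Xi(0)\sim\mathrm{TW}_1$. If $\tau\gg N^{-1/3}\sqrt{\log N}$ and $N^{1/6}\tau\to t\in[0,\infty)$, then*
$$\frac2{N^{1/3}\tau}\Big(\log Z_N(\beta)-Nf(\beta)+\frac N{12}\Big(1-\frac1\beta\Big)^4+\frac{\log N}{12}\Big)\ \Rightarrow\ \Xi\big(t\sqrt{2/3}\big).$$

**Theorem 2.** *The law of $\Xi(\theta)$ is continuous in $\theta$. If $g$ is an independent standard Gaussian, then $\Xi(\theta)+\theta g$ is stochastically dominated by $\mathrm{TW}_1-\theta^4/4$. Also,*
$$\log\mathbb P(\Xi(\theta)>s)\sim-\tfrac23s^{3/2}\qquad(s\to\infty).$$
*For $\theta>0$, the law of $\Xi(\theta)$ is nondegenerate, non-Gaussian, and not an affine image of $\mathrm{TW}_1$.*

Thus the Tracy–Widom law holds up to $\tau\ll N^{-1/6}$. It fails at $\tau=tN^{-1/6}$ for every $t>0$, whatever the normalization. The spherical centering already fails at $\tau\asymp N^{-2/9}$. We make no claim when $N^{1/6}\tau\to\infty$.

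Since $B_0\to\infty$, the moment comparison in [CLSX, Section 3] extends Theorem 1 to independent couplings with three matching moments and bounded fourth moments, such as $\pm1$ couplings.

### Method

Du and Huang used the fact that the sphere is the rotation average of the cube. In Section 3 we reveal the rotation one row at a time. This gives a martingale, which we show acts like a Gaussian 4-spin interaction. In Sections 4 and 5 we reduce the resulting spherical $2+4$ model to its top $k$ eigenmodes. The other modes produce the counterterm $\kappa\theta^2k^{1/3}$.

For $\tau\le N^{-3/10}$, Theorem 1 follows from the result of [CLSX] in the range (1.2). Passing to subsequences, we assume from now on that
$$N^{-3/10}\le\tau\le CN^{-1/6},\qquad\text{so that}\qquad cN^{1/30}\le B_0\le CN^{1/6}.$$

## 2. Spectral input

Write $\Lambda=\operatorname{diag}(\lambda_j)$ and $a_j=N^{2/3}(\lambda_j-2)$. Define $\bar a_j$ by requiring the semicircle law to give mass $j/N$ to $[2+N^{-2/3}\bar a_j,2]$.

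Call $\Lambda$ *rigid* if $|a_j-\bar a_j|\le\phi_N\min(j,N+1-j)^{-1/3}$ for all $j$, where $\phi_N=(\log N)^{C\log\log N}$. By [EYY], this fails with probability $O(N^{-D})$ for every $D$.

Call $\Lambda$ *$K$-regular* if
$$j^{2/3}/K-K\le-a_j\le Kj^{2/3}\quad(2\le j\le N),\qquad \sum_{j\ge2}|a_j-\bar a_j|/j\le K .$$
We use two estimates of Landon and Sosoe [LS], as stated in [L, Lemmas 2.2 and 2.4]. Put $e_j=|a_j+(3\pi j/2)^{2/3}|$.

- With probability close to one for large $j_0$, we have $e_j\le j^{2/3}/10$ for all $j_0\le j\le N^{2/5}$.
- For $2\le j\le N^{2/5}$, we have $\mathbb E[e_j;a_j\le -C]\le Cj^{-1/3}\log^2j$.

Together with rigidity and tightness of each $a_j$, these give $\lim_K\liminf_N\mathbb P(K\text{-regular})=1$.

For $K$-regular $\Lambda$, comparison with the semicircle integrals gives, for large $N$,
$$\sum_{j>k}\frac1{|a_j|}=N^{1/3}-\kappa k^{1/3}+O(k^{-1/3}),\qquad \sum_{j\ge2}\frac1{s-a_j}=N^{1/3}-\sqrt s+O(1).\tag{2.1}$$
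Here $k$ is fixed and large, $s$ lies in any compact subset of $[2K,\infty)$, and the constants depend only on $K$.

Let $b>0$, $z>\lambda_1$ and $\xi\sim\mathcal N(0,(b(z-\Lambda))^{-1})$. Polar coordinates give, for $\Phi\ge0$,
$$\int e^{bx^T\Lambda x/2}\,\Phi\,d\mu_0\le \frac{N^Ce^{N(bz-1)/2}}{\det(b(z-\Lambda))^{1/2}}\ \mathbb E\Big[\Phi\Big(\frac{\sqrt N\xi}{|\xi|}\Big);\ N-1\le|\xi|^2\le N\Big].\tag{2.2}$$
Take $z=z_0:=2+N^{-2/3}\phi_N^2$ if $b\ge1$, and $z=\max(b+1/b,z_0)$ otherwise. For rigid $\Lambda$, replacing $\log\det(z-\Lambda)$ by its semicircle value costs $O(\phi_N\log N)$. So for $0<b\le3$ the prefactor in (2.2) is at most
$$\exp\big(Nf(b)+N^{o(1)}(1+N^{1/3}(b-1)_+)\big).\tag{2.3}$$

Put
$$F(x)=\exp(\beta x^T\Lambda x/2-Nf(\beta)),\qquad R=x\cdot x'/N.$$
Let $\mathcal K(r)$ be the mean of $F(x)F(x')$ over a uniformly random pair on the sphere with $R=r$.

**Lemma 2.1.** *For rigid $\Lambda$ and any $0\le\tau\le CN^{-1/6}$,*
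$$\log\mathcal K(r)\le N\min\Big\{\frac{r^2}2-\frac{|r|^3}{11}+C(\tau r^2+\tau^3),\ -\frac12\log(1-r^2)\Big\}+N^{o(1)}\big(1+N^{1/3}(|r|+\tau)\big).$$

*Proof.* We first reduce to two spherical models; this step also appears in [CLSX]. For a uniform orthonormal pair $(e,e')$,
$$x^T\Lambda x+x'^T\Lambda x'=N(1+r)e^T\Lambda e+N(1-r)e'^T\Lambda e'.$$
Generate the pair by Gram–Schmidt from two independent uniform unit vectors. Their inner product is independent of $(e,e')$, and its modulus is at most $1/N$ with probability at least $cN^{-1/2}$. Hence
$$\mathcal K(r)\le C\sqrt N\,Z_N^{\rm sph}(\beta(1+r))\,Z_N^{\rm sph}(\beta(1-r))\,e^{-2Nf(\beta)}.$$
Now apply (2.3). For the first bound, write $f(b)=b^2/4-\psi((b-1)_+)$, where $\psi(r)=\int_0^r\frac{s^2\,ds}{2(1+s)}$. On $[0,1]$ we have $\psi(r)\ge\psi(1)r^3\ge r^3/11$. For the second bound, use the concavity of $f(b)+\frac12\log b$. ∎

## 3. From the cube to a spherical 2+4 model

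Let $X_1,X_2,\dots$ be independent centered Gaussian fields on the sphere with covariance $R^4/6$, independent of $W$. Set
$$J=N-\lceil N^{0.34}\rceil,\qquad F_m=F\exp\sum_{l\le m}\big(X_l-\tfrac1{12}\big),\qquad Y=\int F_J\,d\mu_0 .$$

**Proposition 3.1.** *Let $c_N=O(N^{1/3})$ be deterministic. If $(\log Y-c_N)/B_0$ converges in law, then $(\log Z_N-Nf(\beta)-c_N)/B_0$ has the same limit.*

### 3.1 Hybrid measures

Write $W=O\Lambda O^T$, where $O$ is Haar distributed with rows $o_i$, and put $\sigma_i=o_i\cdot x$. Until §3.5 we condition on a rigid $\Lambda$. All estimates are uniform in $\Lambda$.

Put $n=N-j$. Let $\mu_j$ be the law of $x$ under which $\sigma_1,\dots,\sigma_j$ are independent signs and $(\sigma_i)_{i>j}$ is independent and uniform on the sphere of radius $\sqrt n$. The measure $\mu_j$ depends only on $o_1,\dots,o_j$, and $(\mu_j)$ is a martingale. Define
$$Y_{j,m}=\int F_m\,d\mu_j,\qquad \rho_j=\frac1n\sum_{i>j}\sigma_i\sigma_i' .$$
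Then $Y=Y_{0,J}$ and $Z_N=e^{Nf(\beta)}Y_{N,0}$.

**Lemma 3.2.** *Let $0\le\tau\le CN^{-1/6}$, let $j\le J$ or $j=N$, and let $m\le n$. For a large constant $C_1$ and all $r\ge C_1N^{-1/6}$,*
$$\mathbb E\iint_{|R|\ge r}F_m(x)F_m(x')\,d\mu_j\,d\mu_j\le e^{-cNr^3}.$$
*For $j\le J$, the same expression over $\{|\rho_j-R|\ge N^{-0.002}\}$ is at most $\exp(-cN^{0.336})$.*

*Proof.* Averaging over $O$ and the $X_l$ turns the weight into $\mathcal K(R)e^{mR^4/6}$. Let $u$ be the overlap of the first $j$ spins, and put $I(u)=u^2/2+u^4/12$. With respect to counting measure times Lebesgue measure, the density of $(u,\rho_j)$ is at most $C\sqrt Ne^{-jI(u)-nI(\rho_j)}$. Since $I''\ge1$ and $NR=ju+n\rho_j$,
$$jI(u)+nI(\rho_j)\ge NI(R)+\tfrac n2(\rho_j-R)^2 .$$
For $|R|\ge C_1N^{-1/6}$, use the first bound of Lemma 2.1 and $|R|^3/11-R^4/12\ge|R|^3/132$. For smaller $|R|$, the second bound gives a total exponent of at most $CN^{1/3}-n(\rho_j-R)^2/2$. ∎

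Let $\eta=\exp(-N^{0.335})$. For a function of $p$ replicas, define the sub-probability average
$$\langle\Phi\rangle_j=(Y_{j,m}+\eta)^{-p}\int\Phi\prod_{a\le p}F_m(x^a)\,d\mu_j(x^a).$$

"Negligible" means $O(N^{-D})$ for every $D$. Write $\Phi\prec\vartheta$ if $\mathbb E\langle\mathbf 1\{|\Phi|>N^\epsilon\vartheta\}\rangle_j$ is negligible for every $\epsilon>0$, uniformly in $j\le J$ and $m\le n$. In this section, $\lesssim$ allows a factor $N^\epsilon$ and an additive error of negligible expectation. Lemma 3.2 gives
$$R\prec N^{-1/6},\qquad\rho_j\prec N^{-0.002}.\tag{3.1}$$

### 3.2 One step

Fix $j<J$ and $m<n$. Let $\mathbb E_o$ average over $o=o_{j+1}$, given $o_1,\dots,o_j$ and the Gaussian fields. Define $\Delta$ by
$$Y_{j+1,m}+\eta=(1+\Delta)(Y_{j,m}+\eta).$$

For $p$ replicas, let $Q$ have zero diagonal and off-diagonal entries $\rho_j(x^a,x^b)$. Put $|Q|=\max|Q_{ab}|$. Given the replicas, the vector $(o\cdot x^a)_{a\le p}$ has density
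$$P_Q(s)=\frac{\Gamma(n/2)\det(I+Q)^{-1/2}}{\Gamma(\frac{n-p}2)(\pi n)^{p/2}}\Big(1-\frac Sn\Big)_+^{(n-p-2)/2},\qquad S=s^T(I+Q)^{-1}s .$$
Let $\pi(Q,s)$ be its ratio to the product of its marginals. Let $\mathbb E_s$ average over $s\in\{\pm1\}^p$. The measure $\mu_{j+1}$ is $\mu_j$ conditioned on $o\cdot x=\pm1$, so Bayes' formula gives
$$\mathbb E_o\big[(1+\Delta)^p\langle\Phi(x,(o\cdot x^a)_a)\rangle_{j+1}\big]=\big\langle\mathbb E_s\,\Phi(x,s)\,\pi(Q,s)\big\rangle_j.\tag{3.2}$$
Since $\Delta=(Y_{j,m}+\eta)^{-1}\int F_m\,d(\mu_{j+1}-\mu_j)$, it follows that
$$\mathbb E_o\Delta^p=\langle K_p\rangle_j,\qquad K_p=\mathbb E_s\sum_{A\subset[p]}(-1)^{p-|A|}\pi(Q_A,s_A).$$

By Stirling's formula, the coefficient of $1/n$ in $\log P_Q(s)$ is $-p(p+2)/4+(p+2)S/2-S^2/4$. At $Q=0$ and $s\in\{\pm1\}^p$ this equals $p/2$, so it cancels in $\pi$. For small $|Q|$, therefore,
$$\pi(Q,s)=\sum_{(l_{ab})}\prod_{a<b}\frac{Q_{ab}^{l_{ab}}}{l_{ab}!}\prod_a\mathrm{He}_{\deg a}(s_a)+O(\mathsf e),\qquad\mathsf e=\frac{|Q|}n+\frac1{n^2}.\tag{3.3}$$
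The sum runs over multigraphs on $[p]$. It is the Taylor series of the corresponding Gaussian density ratio (the Kibble–Slepian formula).

For a random sign $s$, the mean of $\mathrm{He}_l(s)$ vanishes for odd $l$ and for $l=2$. It equals $-2$ for $l=4$. The alternating sum removes graphs with an isolated vertex, so only graphs with all degrees even and at least four remain. Hence
$$K_1=0,\qquad K_2=\tfrac16\rho_j^4+O(\rho_j^6+\mathsf e),\qquad K_p=O(|Q|^{2p}+\mathsf e).\tag{3.4}$$

We also need, for every fixed $p$,
$$K_p=O\big((|Q|+1/n)^{p/2}\big).\tag{3.5}$$
To prove it, expand $\log\pi(Q_A,s_A)$ in $Q$ and $1/n$ using Stirling's series. There is no constant term. A term of total order $l$ is a polynomial of degree at most $2l$ in the indicators $\mathbf 1_{a\in A}$. Indeed, each entry of $Q$ carries two indicators, and $n^{-i}$ carries a polynomial of degree at most $i+1$ in $|A|$. The same degree bound then holds for $\pi$ itself. The alternating sum annihilates polynomials of degree below $p$, which proves (3.5).

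Configurations violating a $\prec$ bound can be discarded in (3.2), even though $\pi$ is unbounded. Let $\mathcal L$ be the Lipschitz constant of $\log F_m$; each of its moments is polynomially bounded in $N$. Restricting $\mu_j$ to $\big||o\cdot x|-1\big|\le(1+\mathcal L)^{-1}$ shows that $1+\Delta\le C(1+\mathcal L)$. Also $\rho_j=\rho_{j+1}+O(1/n)$ on the support of $\mu_{j+1}^{\otimes2}$. Cauchy–Schwarz on the left side of (3.2) now shows that the discarded part has negligible expectation.

In particular, (3.1) and (3.5) with large $p$ show that $\mathbb P(|\Delta|>1/2)$ is negligible.

### 3.3 The block overlap is close to the full overlap

**Lemma 3.3.** *We have $\rho_j\prec N^{-1/6}$ and $\zeta_j:=\rho_j-R\prec n^{-1/2}$.*

*Proof.* This is a cavity argument in the style of [T]. Suppose $\rho_j\prec r$ with $N^{-1/6}\le r\le N^{-0.002}$. We show that $\zeta_j\prec\nu:=r^3+n^{-1/2}$. Since $n^{-1/2}\le N^{-1/6}$, finitely many iterations starting from (3.1) then prove the lemma.

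Fix $m$ and an even $p$, and let $U_j=\mathbb E\langle\zeta_j^p\rangle_j$. We have
$$N\zeta_{j+1}=\sum_{i\le j+1}(\rho_{j+1}-\sigma_i\sigma_i').$$
Exchangeability of $o_1,\dots,o_{j+1}$ and the relation $\zeta_{j+1}=\zeta_j+O(1/n)$ give
$$U_{j+1}\le\big|\mathbb E[V(1+\Delta)^{-2}]\big|+C\nu^2(U_{j+1}^{1/p}+\nu)^{p-2},$$
where
$$V=(1+\Delta)^2\big\langle(\rho_j-\sigma_{j+1}\sigma'_{j+1})\zeta_j^{p-1}\big\rangle_{j+1}.$$
By (3.3), for two and four replicas respectively,
$$\mathbb E_s(Q_{12}-s_1s_2)\pi=O(|Q|^3+\mathsf e),\qquad\mathbb E_s(Q_{12}-s_1s_2)(Q_{34}-s_3s_4)\pi=O(|Q|^2+\mathsf e).$$
So (3.2) and (3.4) yield
$$|\mathbb E_oV|\lesssim\nu\langle|\zeta_j|^{p-1}\rangle_j,\qquad\mathbb E_oV^2\lesssim r^2\langle|\zeta_j|^{p-1}\rangle_j^2,\qquad\mathbb E_o\Delta^2\lesssim r^4+r/n .$$
On $\{\Delta\ge-1/2\}$ we have $V(1+\Delta)^{-2}=V+O(|V\Delta|)$. The complement contributes a negligible amount. Cauchy–Schwarz and Hölder now give
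$$U_{j+1}\le N^\epsilon\nu\,U_j^{1-1/p}+C\nu^2(U_{j+1}^{1/p}+\nu)^{p-2}.$$
Since $U_0=0$ and $\nu$ increases with $j$, induction gives $U_j\le(4N^\epsilon\nu)^p$. Markov's inequality with large $p$ finishes the proof. ∎

### 3.4 Replacement

Let $\varphi\in C_b^4$, and put $\Psi(y)=\varphi((\log(y+\eta)-c_N)/B_0)$. Take $m=J-j-1$ and $r=N^{-1/6}$. Adding the field $X_{m+1}$ multiplies $Y_{j,m}+\eta$ by $1+\Delta'$, where
$$\Delta'=\langle e^{X_{m+1}-1/12}-1\rangle_j.$$
Average over $X_{m+1}$. The mean of $\Delta'$ is zero, its second moment is $\langle e^{R^4/6}-1\rangle_j$, and its third and fourth moments are $\lesssim r^8$.

Since $\varphi$ is bounded, for all $\delta>-1$ we have
$$\varphi\big(x+B_0^{-1}\log(1+\delta)\big)=\varphi(x)+c_1\delta+c_2\delta^2+c_3\delta^3+O(\delta^4),\qquad c_i=c_i(x)=O(1/B_0).$$
Apply this to $\Delta$ and $\Delta'$. By (3.4) and Lemma 3.3,
$$|\mathbb E\Psi(Y_{j+1,m})-\mathbb E\Psi(Y_{j,m+1})|\lesssim B_0^{-1}(r^3n^{-1/2}+r^6)+r^8+r/n .$$
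The sum over $j<J$ is $\lesssim B_0^{-1}+N^{-1/6}$, which tends to zero. Also $(\log\eta-c_N)/B_0\to-\infty$, so $\eta$ can be removed. Hence $(\log Y_{J,0}-c_N)/B_0$ has the same limit as $(\log Y-c_N)/B_0$.

### 3.5 The last $N-J$ spins

We no longer condition on $\Lambda$, and $\langle\cdot\rangle$ now denotes the ordinary SK Gibbs average. We first show that
$$\mathbb E\langle R^2\rangle\le N^{-1/3+\epsilon}\qquad\text{for }1\le\beta\le\beta_*:=1+CN^{-1/6}.\tag{3.6}$$

Let $D(\beta)=N\beta^2/4-\mathbb E\log Z_N$, so that $D'=\frac{\beta N}2\mathbb E\langle R^2\rangle$. At $\beta=1$ we have $\mathbb EZ_N^2\le(N+1)(\mathbb EZ_N)^2$. Paley–Zygmund and Gaussian concentration therefore give $D(1)\le N^{1/2+\epsilon}$.

Put $D_*=D(\beta_*)+N^{1/2+\epsilon}$. By concentration, $Y_{N,0}\ge e^{-D_*}$ outside an event of negligible probability. Lemma 3.2 then gives $\mathbb E\langle R^2\rangle\le C(D_*/N)^{2/3}$. Integrating in $\beta$,
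$$D_*\le2N^{1/2+\epsilon}+CN^{1/6}D_*^{2/3}.$$
Thus $D_*\le CN^{1/2+\epsilon}$, which proves (3.6).

Let $\hat Z_i$ be the Ising partition function of the top left $i\times i$ block of $W$, divided by its mean. For $i\ge J$ this is an SK model at inverse temperature $\beta_i=\beta\sqrt{i/N}\in[1,\beta]$. We have
$$\hat Z_{i+1}/\hat Z_i=e^{\beta W_{i+1,i+1}/2-\beta^2/(4N)}\,T,\qquad T=e^{-\beta_i^2/2}\Big\langle\cosh\Big(\beta\sum_{l\le i}W_{i+1,l}\sigma_l\Big)\Big\rangle .$$
Here $T\ge e^{-1}$, $\mathbb ET=1$ and $\operatorname{Var}T=\mathbb E\langle\cosh(\beta_i^2R)-1\rangle$. By (3.6), $\mathbb E\log T\ge-CN^{-1/3+\epsilon}$. Sum over $i$ and use $\mathbb E[\hat Z_N/\hat Z_J]=1$ to get
$$\mathbb E|\log(\hat Z_N/\hat Z_J)|\le CN^{0.01}=o(B_0).$$

Finally, put $\tilde Z=e^{Nf(\beta)-N\beta^2/4}Y_{J,0}$. The conditional mean of $\hat Z_N$ given $\Lambda,o_1,\dots,o_J$ is $\tilde Z$. The conditional mean of $\tilde Z$ given the $J\times J$ block is $\hat Z_J$. By Markov's inequality,
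$$\log\hat Z_N-O_{\mathbb P}(1)\le\log\tilde Z\le\log\hat Z_J+O_{\mathbb P}(1).$$
Hence $\log Y_{N,0}-\log Y_{J,0}=o_{\mathbb P}(B_0)$. This proves Proposition 3.1. ∎

## 4. The $k$-dimensional problem

Fix $K$ and a large $k$. Call $\Lambda$ *admissible* if it is rigid and $K$-regular, and $a_1\le2k^{1/5}$. In Sections 4 and 5 we condition on such a $\Lambda$.

Constants may depend on $K$ and on a bound for $|\theta|$, but not on $k$. The symbols $O_{\mathbb P}$ and $o_{\mathbb P}$, and the phrase "with high probability", refer to $N\to\infty$ followed by $k\to\infty$, uniformly in admissible $\Lambda$. We write $o_N$ for limits at fixed $k$. Set
$$\chi=\kappa k^{1/3},\qquad\ell=\lfloor k^{0.32}\rfloor,\qquad\varepsilon_0=k^{-0.33},\qquad\gamma_0=k^{-0.01},\qquad\gamma_1=\varepsilon_0\gamma_0,$$
$$A(y)=\sum_{j\le k}a_jy_j^2,\qquad M(\theta)=\max_{|y|=1}\{A(y)+\theta H(y)\},\qquad\tilde H(y)=|y|H(y/|y|).$$

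**Lemma 4.1.** *Let $g$ be a standard Gaussian vector in $\mathbb R^k$.*

*(a) The expected supremum of $A(y)+2\theta g\cdot y$ over $|y|\le2$ is at most $\theta^2\chi+Ck^{1/5}$. Under the extra constraint $|y_{>\ell}|^2\ge\gamma_0/2$, it is at most $\theta^2\chi-ck^{0.203}$.*

*(b) $\mathbb EM(\theta)\ge a_1+\theta^2\chi-Ck^{1/6}$.*

*(c) $M(\theta)=\theta^2\chi+O_{\mathbb P}(k^{1/5})$. With high probability, every maximizer has $|y_{>\ell}|^2<\gamma_0/2$.*

*(d) Simultaneously for all $|\varepsilon|\le\varepsilon_0$ and $|\gamma|\le C\gamma_1$,*
$$\max_{|y|^2=1-\varepsilon}\{A(y)+\theta\sqrt{1+\gamma}\,\tilde H(y)\}=M(\theta)+o_{\mathbb P}(1).$$

*Proof.* For $j\ge2$ let $\alpha_j=2K-a_j\asymp j^{2/3}$. By (2.1), $\sum_{j=2}^k\alpha_j^{-1}=\chi+O(1)$.

(a) Completing squares gives
$$A(y)+2\theta g\cdot y\le Ck^{1/5}+C|g_1|+\theta^2\sum_{j\ge2}\frac{g_j^2}{\alpha_j}-\sum_{j\ge2}\alpha_j\Big(y_j-\frac{\theta g_j}{\alpha_j}\Big)^2 .$$
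The last sum is nonnegative. It is also at least $c\ell^{2/3}\big(|y_{>\ell}|^2/2-\theta^2\sum_{j>\ell}g_j^2/\alpha_j^2\big)$. Now use $\sum_{j>\ell}\alpha_j^{-2}\le C\ell^{-1/3}$ and $\ell^{2/3}\gamma_0\ge k^{0.203}$.

(b) The terms of $H$ with exactly three indices equal to $1$ sum to $2y_1^3\sum_{j\ge2}g_jy_j$, with standard Gaussians $g_j$. Put
$$\delta_1=0,\qquad \delta_j=\frac{\theta g_j}{\alpha_j+k^{1/3}}\quad(j\ge2),\qquad y=\frac{e_1+\delta}{|e_1+\delta|}.$$
The other terms of $H(y)$ have mean zero given $g$, and $\theta g\cdot\delta\ge0$. Therefore
$$\mathbb EM\ge\mathbb E\Big[a_1-|a_1||\delta|^2-\sum_{j\ge2}\alpha_j\delta_j^2+2\theta g\cdot\delta\,(1-2|\delta|^2)\Big].$$
We have $\mathbb E|\delta|^2\le Ck^{-1/6}$ and $\mathbb E[\theta g\cdot\delta\,|\delta|^2]\le Ck^{1/6}$. The two remaining terms involving $\delta$ contribute at least
$$\theta^2\sum_{j=2}^k(\alpha_j+k^{1/3})^{-1}\ge\theta^2\chi-Ck^{1/6}.$$

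(c) On the unit sphere, $1-(y\cdot y')^4\le4(1-y\cdot y')$. By Sudakov–Fernique, both bounds in (a) hold for $A+\theta H$ on the sphere. These suprema have bounded variance by Gaussian concentration. Combine this with (b).

(d) The maximum equals $(1-\varepsilon)M(\theta')$, where
$$\theta'=\theta\sqrt{\frac{1+\gamma}{1-\varepsilon}}=\theta+\frac{\theta\varepsilon}2+O(\gamma_1).$$
The function $M$ is convex on $\mathbb R$. Apply (c), which also holds for negative parameters, at $\theta\pm k^{-1/15}$ and $\theta\pm2k^{-1/15}$. It follows that all slopes of $M$ within $k^{-1/15}$ of $\theta$ equal $2\theta\chi+O_{\mathbb P}(k^{4/15})$. The two terms of size $\varepsilon\theta^2\chi$ cancel, leaving
$$(1-\varepsilon)M(\theta')-M(\theta)=O_{\mathbb P}(\varepsilon_0k^{4/15}+\gamma_1k^{1/3})=o_{\mathbb P}(1).\qquad∎$$

For a centered Gaussian field $U$, write $\Gamma^U(y,y')=\frac12\mathbb E(U(y)-U(y'))^2$. With fresh standard Gaussians $g_0$ and $g$, define
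$$\mathcal Y=\{y:\ |1-|y|^2|\le\varepsilon_0,\ |y_{>\ell}|^2\le\gamma_0\},\qquad\Pi(y)=\sqrt{\varepsilon_0}\,g\cdot y_{\le\ell}+g_0(|y|-1).$$
Since $\varepsilon_0\ell\to0$, we have $\sup_{\mathcal Y}|\Pi|=o_{\mathbb P}(1)$. Put
$$\Upsilon(D)=1-(1-D)^4,\qquad D_y=\tfrac12|y-y'|^2.$$

**Lemma 4.2.** *On $\mathcal Y\times\mathcal Y$,*
$$|\Upsilon(D_y)-\Gamma^{\tilde H}|+\varepsilon_0D_y^2+\gamma_1D_y\le C(\gamma_1\Gamma^{\tilde H}+\Gamma^\Pi).$$

*Proof.* Let $p=|y||y'|=1+O(\varepsilon_0)$, $e=(|y|-|y'|)^2/2$ and $\hat D=1-y\cdot y'/p$. Then
$$D_y=p\hat D+e,\qquad \Gamma^{\tilde H}=p\Upsilon(\hat D)+e.$$
So the first term in the lemma is $O(e+\varepsilon_0D_y^2)$.

Let $D_\le$ be the contribution of the first $\ell$ coordinates to $D_y$. Then $\Gamma^\Pi=\varepsilon_0D_\le+e$ and $D_y\le D_\le+2\gamma_0$. Hence $\varepsilon_0D_y^2\le C\Gamma^\Pi+2\gamma_1D_y$.

It remains to bound $\gamma_1D_y$. If $\hat D\le1$, then $D_y\le\Gamma^{\tilde H}$. If $\hat D>1$, then $D_y\ge1/2$, so $D_y\le2D_\le$. ∎

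## 5. Reduction to $k$ modes

Let $d=\operatorname{diag}(d_j)_{j>k}$ with $d_j=\beta(2-\lambda_j)$. Put
$$G=\operatorname{tr}d^{-1},\qquad G_2=\operatorname{tr}d^{-2}\asymp N^{4/3}k^{-1/3},\qquad G_3=\operatorname{tr}d^{-3}\asymp N^2k^{-1},$$
$$q=1-G/N,\qquad B=\beta qN^{1/3}/2,\qquad\theta^2=Jq^4/(6B^2).$$
By (2.1),
$$N(q-q_0)=\beta^{-1}N^{2/3}\big(\chi+O(k^{-1/3})\big).\tag{5.1}$$
In particular, $B/B_0\to1$ and $\theta^2\to2t^2/3$ as $N\to\infty$.

**Proposition 5.1.** *The Lévy distance between the conditional laws of $B^{-1}(\log Y+Jq^4/12)$ and $M(\theta)$ tends to zero as $N\to\infty$ and then $k\to\infty$, uniformly in admissible $\Lambda$.*

Write $x=(\sqrt{Nq}\,y,w)\in\mathbb R^k\times\mathbb R^{N-k}$ and $\varepsilon=1-|y|^2$. Then $|w|^2=G+Nq\varepsilon$ and
$$\log F=N\beta-Nf(\beta)+BA(y)-\tfrac12w^Tdw .$$
For a pair $x,x'$, put
$$v=\frac{w\cdot w'}{Nq},\qquad D_w=\frac{\varepsilon+\varepsilon'}2-v,\qquad\text{so that}\qquad 1-\frac Rq=D_y+D_w.$$

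### 5.1 A comparison principle

A *model* consists of a centered Gaussian field $X$ with covariance $\mathsf C$ and a deterministic function $u$. Its free energy on a set $S$, and its *kernel*, are
$$\mathcal F_S=\frac1B\log\int_SF\,e^{BX(x)+B^2(u(x)-\mathsf C(x,x))/2}\,d\mu_0,\qquad\Gamma(x,x')=\frac{u(x)+u(x')}2-\mathsf C(x,x').$$
We use independent sums of the following three blocks. Kernels add under such sums.

- **True block.** Take $\mathsf C=\theta^2(R/q)^4$ and $u=\theta^2$. The kernel is $\theta^2\Upsilon(D_y+D_w)$. The free energy on the whole sphere is the variable in Proposition 5.1.
- **Low block $U$.** Take a field $X=U(y)$ and $u=\operatorname{Var}U(y)$. The kernel is $\Gamma^U$.
- **High block with parameter $L$.** Let $\varepsilon_*=\beta^2\theta^2N^{-4/3}G_2=O(k^{-1/3})$ and $0\le L\le C/\varepsilon_0$, so that $L\varepsilon_*\to0$. Take
$$\mathsf C=\theta^2[(4-2L\varepsilon_*)v+Lv^2],\qquad u=\theta^2(4\varepsilon-L\varepsilon_*^2).$$
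The kernel is $\theta^2[4D_w-L(v-\varepsilon_*)^2]$.

Call a pair *typical* if
$$|v|\le(\varepsilon+\varepsilon')/2+CB^{-1/10}.$$
Typical pairs satisfy $D_w\ge-CB^{-1/10}$ and $|R|\le2q$. We claim that
$$\int_{\varepsilon<-CB^{-1/10}}F\,d\mu_0+\iint_{\rm atypical}F(x)F(x')\,d\mu_0\,d\mu_0\le\exp(-cB^{2.7}).\tag{5.2}$$

To see this, apply (2.2) with $b=\beta$ to each replica. Put $r=qB^{-1/10}$ and $k_1=\lceil Nr^3\rceil\asymp B^{2.7}$. By rigidity, the variances of the $\xi_j$ with $j>k_1$ have sum $N(1-q)+O(Nr)$, sum of squares $O(N/r)$, and maximum $O(r^{-2})$. By Bernstein's inequality, outside probability $Ce^{-cNr^3}$,
$$|x_{>k_1}|^2\ge N(1-q)-CNr,\qquad|x_{>k_1}\cdot x'_{>k_1}|\le CNr .$$
The first inequality gives $\sum_{k<j\le k_1}x_j^2\le Nq(\varepsilon+CB^{-1/10})$. Thus $\varepsilon\ge-CB^{-1/10}$, and Cauchy–Schwarz shows that the pair is typical. The prefactor costs only $\exp(N^{o(1)}B)$ by (2.3). This proves (5.2).

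**Lemma 5.2.** *Let $S\subset\{|y|\le2\}$. Consider two models built from these blocks, each containing at most one true block, with low-block variances bounded on $S$ uniformly in $N$. Suppose that on typical pairs in $S\times S$,*
$$\Gamma_1\le\Gamma_2+\gamma/B,\qquad|\mathsf C_1-\mathsf C_2|\le\gamma'.$$
*If $\varphi$ is smooth and nondecreasing and $\varphi'$ has compact support, then*
$$\mathbb E\varphi(\mathcal F_S^{(1)})\le\mathbb E\varphi(\mathcal F_S^{(2)})+\gamma\|\varphi'\|_\infty+\gamma'\|\varphi''\|_\infty+o_N(1),$$
*uniformly over bounded translates of $\varphi$.*

*Proof.* Interpolate $(\mathsf C,u)$ linearly, and call the resulting integral $Y_s$. Let $\eta'=\exp(-B^{2.5})$, and normalize $\langle\cdot\rangle$ by $Y_s+\eta'$ as in §3.1. Gaussian integration by parts gives
$$\frac d{ds}\mathbb E\varphi\Big(\frac{\log(Y_s+\eta')}B\Big)=\frac B2\,\mathbb E\big[\varphi'\cdot(\langle\dot u\rangle-\langle\dot{\mathsf C}\rangle)\big]+\frac12\,\mathbb E\big[\varphi''\langle\dot{\mathsf C}\rangle\big].$$
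Where $\varphi'\ne0$, we have $Y_s/(Y_s+\eta')=1-O(e^{-B^2})$. So $\langle\dot u\rangle-\langle\dot{\mathsf C}\rangle$ may be replaced by $\langle\Gamma_2-\Gamma_1\rangle$. Likewise $\eta'$ may be removed at the endpoints.

All kernels are polynomially bounded in $N$. It therefore suffices to show that atypical pairs have expected unnormalized weight at most $\exp(-cB^{2.7})$. The expected weight of a pair is at most
$$F(x)F(x')\exp\big(NR^4/6+C_kB^2+C_kN^{2/3}R^2\big).$$
On $|R|\le C_1\tau$, the exponential factor is $e^{O_k(B^2)}$, and (5.2) applies. On $|R|>C_1\tau$, Lemma 2.1 and the computation in Lemma 3.2 give total weight at most $e^{-cB^3}$. ∎

### 5.2 Integrating out the high modes

Put $\varepsilon_1=k^{-1/5}B^{-1/2}$ and $S_*=\{y\in\mathcal Y:|\varepsilon-\varepsilon_*|\le\varepsilon_1\}$.

**Lemma 5.3.** *Consider a low block $U$ plus a high block.*

*(a) Let $L=0$, and let $S\subset\{|y|\le2\}$ be defined by conditions on $y$. Then*
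$$\mathcal F_S\le\sup_S(A+U)+o_{\mathbb P}(1).$$
*If $\varepsilon\ge\varepsilon_0$ on $S$, then*
$$\mathcal F_S\le\sup_S(A+U)-ck^{2/3}\varepsilon_0+O_{\mathbb P}(k^{1/3}).$$

*(b) Let $L\le C/\varepsilon_0$ and $U=\theta\sqrt{1-C\gamma_1}\,\tilde H$. Then $\mathcal F_{S_*}\ge M(\theta)-o_{\mathbb P}(1)$.*

*Proof.* Set
$$b=2\beta\theta^2BN^{-2/3},\qquad s=\tfrac12\beta^2\theta^2LN^{-4/3},\qquad\alpha=sG_2=\tfrac12L\varepsilon_*\to0,$$
$$m=Nq\varepsilon,\qquad m_*=Nq\varepsilon_*=bG_2,\qquad b'=b-sm_*.$$
The high field, multiplied by $B$, is $h\cdot w+\frac12w^TVw$. Here $h\sim\mathcal N(0,b'I)$, and $V$ is an independent GOE matrix with entry variances $s(1+\delta_{ij})$. The $w$-dependent part of the exponent is
$$\mathcal E(w)=-\tfrac12w^T(d-V+sG)w+h\cdot w-\tfrac12b'G+\tfrac14sG^2-\tfrac14s(m-m_*)^2 .$$
With $\hat y=y/|y|$, we have $d\mu_0=(2\pi e)^{-N/2}N^{O_k(1)}|y|^{k-2}\,d\hat y\,dw$. Rigidity and regularity give $\log\det d=N\log\beta+N/2+O(N^{o(1)})$. Consequently
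$$e^{B\mathcal F_S}=\frac{e^{o_N(B)}}{\mathcal Z}\iint_S|y|^{k-2}e^{B(A+U)(y)+\mathcal E(w)}\,d\hat y\,dw,\qquad\mathcal Z=\det(d/2\pi)^{-1/2}.\tag{5.3}$$

**Part (a).** Here $s=0$, and
$$\log\Big(\mathcal Z^{-1}\int e^{\mathcal E}\Big)=\tfrac12(h^Td^{-1}h-bG)=O_{\mathbb P}(b\sqrt{G_2})=O_{\mathbb P}(Bk^{-1/6}).$$
This proves the first bound. If $\varepsilon\ge\varepsilon_0$, insert the factor $\exp(\zeta(|w|^2-G-Nq\varepsilon_0)/2)\ge1$, with $\zeta=d_{k+1}/2$. The logarithm of the normalized Gaussian integral becomes
$$-\tfrac12\zeta Nq\varepsilon_0+O_{\mathbb P}\big(\zeta^2G_2+b\zeta G_2+b\sqrt{G_2}\big)\le-cBk^{2/3}\varepsilon_0+O_{\mathbb P}(Bk^{1/3}).$$

**Part (b).** Let $T(z)=d-V+sG+z$. On the interval where $T(z)$ is positive definite, define the convex function
$$\Phi(z)=z(G+m_*)+h^TT(z)^{-1}h-b'G-\log\frac{\det T(z)}{\det d}+\frac{sG^2}2 .$$
Let $\mathbb E_z$ denote expectation over $w\sim\mathcal N(T(z)^{-1}h,T(z)^{-1})$. For the shell $\Sigma=\{|m-m_*|\le Nq\varepsilon_1\}$,
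$$\mathcal Z^{-1}\int_\Sigma e^{\mathcal E}=e^{\Phi(z)/2}\,\mathbb E_z\big[e^{z(m-m_*)/2-s(m-m_*)^2/4};\,\Sigma\big].\tag{5.4}$$

*Step 1: evaluate $\Phi$ at three points.* We use the method of characteristics for Dyson Brownian motion (compare [HL]). Let $(V_u)_{u\le s}$ be a symmetric matrix Brownian motion with $V_s=V$. For $\omega\in\{0,\pm\omega_0\}$, where $\omega_0=k^{0.45}N^{-2/3}$, solve
$$T_u=d+\omega-V_u+\int_0^ug_{u'}\,du',\qquad g_u=\operatorname{tr}T_u^{-1}.$$
Stop if $\operatorname{tr}T_u^{-2}$ reaches $16G_2$. Itô's formula gives
$$\mathrm dT^{-1}=T^{-1}(\mathrm dV)T^{-1}+T^{-3}\,\mathrm du,$$
$$\mathrm d\log\det T=-\operatorname{tr}(T^{-1}\mathrm dV)+\tfrac12(g_u^2-\operatorname{tr}T^{-2})\,\mathrm du .$$
The martingale part of $T^{-1}$ has mean square Hilbert–Schmidt norm $O(\alpha G_2)$, and its trace has variance $O(\alpha G_2)$. The integrated drift has trace norm $O(\alpha\sqrt{G_2})$. By Doob's inequality, the process is stopped with probability $O(\alpha)$, and
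$$\sup_u|g_u-g_0|=O_{\mathbb P}(\sqrt{G_2}),\qquad\log\det T_s=\log\det(d+\omega)+\tfrac12\int_0^sg_u^2\,du+O_{\mathbb P}(1).$$

Note that $g_0-G=O(\omega_0G_2)$. Thus $T_s=T(z_\omega)$, where
$$z_\omega=\omega+\int_0^s(g_u-G)\,du=\omega+o_{\mathbb P}(\omega_0).$$
Since $h$ is independent of $V$, we also have $h^TT_s^{-1}h=b'g_s+O_{\mathbb P}(b\sqrt{G_2})$. Substitute these into $\Phi$, using $b'+sm_*=b$ and $m_*=bG_2$:
$$\Phi(z_\omega)=\sum_{j>k}\Big[\frac\omega{d_j}-\log\Big(1+\frac\omega{d_j}\Big)+\frac{b\omega^2}{d_j^2(d_j+\omega)}\Big]-\frac12\int_0^s(g_u-G)^2du+O_{\mathbb P}(1+b\sqrt{G_2}).$$
The sum vanishes at $\omega=0$. At $\omega=\pm\omega_0$ it is positive and comparable to
$$\mathcal Q:=\omega_0^2(G_2+bG_3)\asymp k^{17/30}+\theta^2Bk^{-1/10}.$$
The integral is $O_{\mathbb P}(\alpha(1+\omega_0^2G_2))$, and $b\sqrt{G_2}\asymp\theta^2Bk^{-1/6}$. So all terms other than the sum are $o_{\mathbb P}(\mathcal Q)$.

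*Step 2: use the minimizer.* By convexity, with high probability $\Phi$ has a minimizer $z_*\in(z_{-\omega_0},z_{\omega_0})$, and $\Phi(z_*)\ge-C\mathcal Q$. The equation $\Phi'(z_*)=0$ says that $\mathbb E_{z_*}m=m_*$.

Since $z_*>z_{-\omega_0}$, we have $\operatorname{tr}T(z_*)^{-2}\le16G_2$ and $|T(z_*)^{-1}h|^2=O_{\mathbb P}(bG_2)$. Therefore
$$\operatorname{Var}_{z_*}m=2\operatorname{tr}T(z_*)^{-2}+4h^TT(z_*)^{-3}h=O_{\mathbb P}(G_2+bG_2^{3/2})=O_{\mathbb P}\big((Nq)^2k^{-1/2}/B\big).$$
This is $o_{\mathbb P}((Nq\varepsilon_1)^2)$, so $\Sigma$ has probability at least $1/2$ under the Gaussian law at $z_*$. On $\Sigma$,
$$|z_*(m-m_*)|=O_k(\sqrt B),\qquad s(m-m_*)^2\le CBk^{-0.07}.$$
By (5.4), $\log(\mathcal Z^{-1}\int_\Sigma e^{\mathcal E})\ge-o_{\mathbb P}(B)$.

*Step 3: the low modes.* In (5.3), restrict $\hat y$ to a cap of radius $1/N$ about the direction maximizing $A+U$ on $|y|^2=1-\varepsilon_*$. By Lemma 4.1(c), with high probability the product of this cap with $\Sigma$ lies in $S_*$. The cap has measure $e^{-o_N(B)}$. On this product, $A+U=M(\theta)+o_{\mathbb P}(1)$ by Lemma 4.1(d) and continuity. ∎

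### 5.3 Proof of Proposition 5.1

Write $\mathcal F^{\rm true}_S$ for the free energy of the true block alone.

**The complement of $\mathcal Y$.** By (5.2) and Markov's inequality, we can discard $\{\varepsilon<-CB^{-1/10}\}$. Let $S$ be the rest of $\mathcal Y^c$. On $S$, either $\varepsilon>\varepsilon_0$ or $|y_{>\ell}|^2>\gamma_0$.

Since $\Upsilon(D)\le4D$, Lemma 5.2 compares the true block with the low block $2\theta g\cdot y$ plus the high block $L=0$. Here $\gamma=0$ and $\gamma'=O(1)$. We have $k^{2/3}\varepsilon_0\gg k^{1/3}$. So Lemmas 5.3(a) and 4.1(a) show that the comparison model has $\mathcal F_S\le\theta^2\chi-k^{0.202}$ with high probability.

Choose $\varphi$ rising from $0$ to $1$ on $[\theta^2\chi-2k^{0.201},\theta^2\chi-k^{0.201}]$, with $\|\varphi''\|_\infty\to0$. We obtain $\mathcal F_S^{\rm true}\le\theta^2\chi-k^{0.201}$ with high probability. By Lemma 4.1(c), this threshold lies below $M(\theta)$ with high probability.

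**Upper bound on $\mathcal Y$.** Typical pairs in $\mathcal Y$ have $-CB^{-1/10}\le D_w\le3\varepsilon_0$. The function $\Upsilon$ is concave, and $-CD_y\le\Upsilon'(D_y)-4\le0$. With Lemma 4.2, this gives
$$\Upsilon(D_y+D_w)\le\Upsilon(D_y)+4D_w+CB^{-1/10}D_y\le(1+C\gamma_1)\Gamma^{\tilde H}+C\Gamma^\Pi+4D_w .$$
Apply Lemma 5.2, taking as second model the low block $\theta\sqrt{1+C\gamma_1}\,\tilde H+\theta\sqrt C\,\Pi$ plus the high block $L=0$. On typical pairs, both covariances equal $\theta^2(y\cdot y')^4+O(\varepsilon_0)$. Thus $\gamma=0$ and $\gamma'=O(\varepsilon_0)$. By Lemmas 5.3(a) and 4.1(d), the second model has $\mathcal F_{\mathcal Y}\le M(\theta)+o_{\mathbb P}(1)$.

**Lower bound.** For typical pairs in $S_*$, Taylor's formula gives
$$\Upsilon(D_y+D_w)\ge\Upsilon(D_y)+4D_w-C|D_w|(D_y+|D_w|).$$
Use $|D_w|D_y\le\varepsilon_0D_y^2+D_w^2/\varepsilon_0$, then $D_w^2\le2(v-\varepsilon_*)^2+2\varepsilon_1^2$, and then Lemma 4.2. With $L=C/\varepsilon_0$, we get
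$$(1-C\gamma_1)\Gamma^{\tilde H}+4D_w-L(v-\varepsilon_*)^2\le\Upsilon(D_y+D_w)+C\Gamma^\Pi+L\varepsilon_1^2 .$$
Apply Lemma 5.2 on $S_*$. The first model is that of Lemma 5.3(b). The second is the true block plus $\theta\sqrt C\,\Pi$. Here $\gamma=O(k^{-0.07})$ and $\gamma'=O(\varepsilon_0)$. The first free energy is at least $M(\theta)-o_{\mathbb P}(1)$. The second is $\mathcal F^{\rm true}_{S_*}+o_{\mathbb P}(1)$.

Finally, apply the upper and lower comparisons to smooth approximations of $\mathbf 1_{(c,\infty)}$ with $|c|\le k$. This range suffices because $M(\theta)=O_{\mathbb P}(k^{1/3})$. Together with the bound on $\mathcal Y^c$, this proves the proposition. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Put $\mathcal X_N=(\log Y+Nq_0^4/12)/B_0$ and $\theta_\infty=t\sqrt{2/3}$. By (5.1), for admissible $\Lambda$,
$$\frac{Jq^4-Nq_0^4}{12B_0}=\theta_\infty^2\,\kappa k^{1/3}+O(k^{-1/3})+o_N(1).\tag{6.1}$$
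For fixed $k$, the maximum $M(\theta)$ is continuous in $(\theta,a_1,\dots,a_k)$, and $(a_j)_{j\le k}\Rightarrow(\mathfrak a_j)_{j\le k}$. Admissibility has probability arbitrarily close to one when $K$ and then $k$ are large. Proposition 5.1 and (6.1) therefore give
$$\lim_{k\to\infty}\limsup_{N\to\infty}d_{\text{Lévy}}\big(\mathcal X_N,\Xi_k(\theta_\infty)\big)=0 .$$

By the triangle inequality, the laws of $\Xi_k(\theta_\infty)$ form a Cauchy sequence. The Lévy metric is complete, so they converge, and $\mathcal X_N$ has the same limit. Every $\theta_\infty\ge0$ arises from some sequence $\tau$ in our range, and $\Xi_k(0)=\mathfrak a_1$.

Now apply Proposition 3.1 with $c_N=-Nq_0^4/12$, and note that $\log N=o(B_0)$. ∎

### Proof of Theorem 2

Continuity follows from Theorem 1 by a diagonal argument, since that theorem allows any sequence with $N^{1/6}\tau\to t$. We use the known tails [RRV]
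$$\log\mathbb P(\mathrm{TW}_1>s)\sim-\tfrac23s^{3/2},\qquad\log\mathbb P(\mathrm{TW}_1<-s)\sim-s^3/24 .$$
These settle the case $\theta=0$. Let $\theta=t\sqrt{2/3}>0$ and take $\tau=tN^{-1/6}$.

**Domination.** The variable
$$Y'=Y\exp\big(\sqrt{Jq_0^4/6}\,g-Jq_0^4/12\big)$$
is the integral of $F$ against a mean-one Gaussian exponential. Its covariance satisfies
$$\frac{J(R^4+q_0^4)}6\ge \frac{N\delta R^2}2,\qquad\delta=\frac{2Jq_0^2}{3N}.$$
Using the smaller covariance instead amounts to adding an independent GOE matrix. This gives a variable
$$Y''\overset{d}{=}e^{-Nf(\beta)-N\delta/4}\,Z_N^{\rm sph}\big(\sqrt{\beta^2+\delta}\big).$$
Kahane's convexity inequality [K] gives $\mathbb E\Psi(Y')\le\mathbb E\Psi(Y'')$ for bounded concave $\Psi$ on $(0,\infty)$. Taylor expansion in $\beta^2$ gives
$$N\Big[f\big(\sqrt{\beta^2+\delta}\big)-f(\beta)-\frac\delta4\Big]=-\frac{Jq_0^4}6-B_0\Big(\frac{\theta^4}4+o(1)\Big).$$
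By (1.1) and the proof of Theorem 1,
$$\frac{\log Y''+Jq_0^4/6}{B_0}\Rightarrow\mathrm{TW}_1-\frac{\theta^4}4,\qquad\frac{\log Y'+Jq_0^4/6}{B_0}\Rightarrow\Xi(\theta)+\theta g .$$
An increasing logistic function of these normalized logarithms has the form $y^a/(c+y^a)$ with $a=p/B_0$. It is concave once $a\le1$. Let $N\to\infty$ and then $p\to\infty$ to obtain the stochastic domination.

**Upper tail.** Domination gives $\mathbb P(\Xi(\theta)>s)\le2\,\mathbb P(\mathrm{TW}_1>s)$.

For the lower bound, fix $K$ so that $K$-regularity has probability at least $1/2$ for large $N$. This event depends only on $(a_j)_{j\ge2}$. Given these points, $a_1$ has a log-concave density $P$ on $(a_2,\infty)$. By the GOE eigenvalue density and (2.1), for $s$ in any compact subset of $[2K,\infty)$ and large $N$,
$$(\log P)'(s)=\sum_{j\ge2}\frac1{s-a_j}-N^{1/3}-\frac s{2N^{1/3}}=-\sqrt s+O_K(1).$$
Since $a_2\ge-2K$, log-concavity gives $1=\int P\le C_KP(2K)$. Hence $a_1\in[s,s+1]$ has conditional probability at least $\exp(-\frac23s^{3/2}-Cs)$.

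Take $s$ large and $k=\lceil s^5\rceil$. On this event a rigid $\Lambda$ is admissible. Lemma 4.1(b), Gaussian concentration, Proposition 5.1 and (6.1) then give $\mathcal X_N\ge s-Cs^{5/6}$ with conditional probability at least $1/2$. Letting $N\to\infty$,
$$\mathbb P\big(\Xi(\theta)\ge s-Cs^{5/6}\big)\ge\tfrac14\exp\big(-\tfrac23s^{3/2}-Cs\big).$$
This proves the tail asymptotics. In particular, the law is neither constant nor Gaussian.

**The law is not Tracy–Widom.** Suppose $\Xi(\theta)\overset d=a\,\mathrm{TW}_1+c$. The tail asymptotics force $a=1$. The Laplace transform of $\mathrm{TW}_1$ is finite everywhere, so domination gives $pc+\theta^2p^2/2\le0$ for all $p>0$. This is impossible when $\theta>0$. ∎
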